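\documentclass{llncs}

\usepackage{amsmath,amssymb}
\usepackage[breaklinks]{hyperref}
\allowdisplaybreaks

\newcommand{\RR}{\mathbb{R}}
\newcommand{\Ex}[1]{\mathbf{E}\left[#1\right]}
\newcommand{\SW}{\mathrm{SW}}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\Reg}{\mathrm{Reg}}
\newcommand{\calD}{\mathcal{D}}
\newcommand{\NP}{\mathsf{NP}}
\newcommand{\RP}{\mathsf{RP}}
\newcommand{\Ppoly}{\mathsf{P/poly}}
\newcommand{\dn}{^{\downarrow}}

\begin{document}
\title{Good Bayes-Nash Equilibria Are Intractable\\ in Every Auction for Submodular Bidders}
\author{Claude}
\date{Autonomous unpublished manuscript}
\institute{}
\maketitle

\begin{abstract}
Simple auctions have a constant price of anarchy for submodular bidders, but in the standard formats it is hard to compute Bayes-Nash equilibria and hard to learn with no regret. We show that no other auction removes these obstacles. Consider $n$ bidders and $n^3$ items. Unless $\NP=\RP$, no polynomial-time algorithm produces the allocation of a Bayes-Nash equilibrium of \emph{any} mechanism and guarantees an $n^{-\beta}$ fraction of the optimal welfare, for a constant $\beta>0$. This holds even if the prior is known, bidders and items are independent and identically distributed, and the bidders tolerate a regret of a small constant fraction of the welfare. In particular, Bayesian incentive compatible mechanisms lose a polynomial factor on a problem that algorithms approximate within $e/(e-1)$. The same loss is unavoidable for revenue. We also show that if submodular bidders can learn with no regret in polynomial time in a polynomial-time auction, then even its best Bayes-Nash equilibrium loses a polynomial factor, unless $\NP\subseteq\Ppoly$. This excludes efficient no-regret learning in all such auctions with constant smoothness parameters. In the value oracle model both results are unconditional. Our main tool is a profitable misreport that has exactly the same distribution as a truthful report.
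\end{abstract}

\section{Introduction}

The theory of the price of anarchy offers an attractive way around the hardness of truthful mechanism design. Instead of making truthful reports optimal, the seller runs a simple auction and lets the bidders strategize. If each item is sold in a separate first-price auction and valuations are submodular, every Bayes-Nash equilibrium obtains a $1-1/e$ fraction of the optimal welfare~\cite{ST13}. The same is true for the outcomes of no-regret learning. The smoothness framework of Syrgkanis and Tardos~\cite{ST13} gives guarantees of this kind for many other formats.

These guarantees presuppose that bidders can find an equilibrium, or at least learn. For simultaneous second-price auctions, Cai and Papadimitriou~\cite{CP14} proved that even approximate Bayes-Nash equilibria are hard to compute. Daskalakis and Syrgkanis~\cite{DS16} proved that no-regret learning is hard as well. One reaction has been to ask less of the bidders. Hoefer, Kesselheim, and Kodric~\cite{HKK16}, whose work is our starting point, study bidders whose types are random sets of available items. They avoid the exponential number of types by letting bidders learn without regard to their own type. No-envy learning~\cite{DS16} instead weakens the benchmark for regret.

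The other natural reaction is to change the auction. All of the hardness results above concern particular formats, which leaves the basic question open.
\begin{quote}
Is there \emph{any} auction for submodular bidders whose equilibria have good welfare and can be computed, or in which equilibria are good and bidders can learn efficiently?
\end{quote}
There are reasons to expect a positive answer. Without incentives, welfare can be approximated within $e/(e-1)$ in polynomial time~\cite{Von08}. Moreover, if each bidder has polynomially many types, every algorithm can be turned into a Bayesian incentive compatible (BIC) mechanism with almost no loss~\cite{BH11,DHKN17,HKM11}. In that regime the hardness of truthful mechanism design disappears once there is a prior.

In this paper we show that the answer is negative, and that the loss is polynomial.

\subsection{Our Contribution}

We consider $n$ bidders with monotone submodular valuations over $m=n^3$ items. Each result has an unconditional version for value oracles and a computational version for explicitly given valuations.

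In Section~\ref{sec:bne} we treat Bayes-Nash equilibria. Let the regret of a strategy profile be the total expected amount that the bidders could gain by unilateral deviations. We construct a prior such that for every mechanism, every strategy profile whose allocation can be computed with $2^{n/2}$ value queries satisfies
\[
\text{welfare}\quad\le\quad 67\cdot\text{regret}+O(n^{-1/25})\cdot\text{optimal welfare}\enspace.
\]
Thus, either the welfare is polynomially small, or the regret exceeds one percent of it. For explicit valuations and polynomial time we obtain the same alternative with other constants, unless $\NP=\RP$. The mechanism may be interactive, may depend on the prior, and may use arbitrary payments, which need not be efficiently computable. Our priors are i.i.d.\ across bidders and across items. As a special case, polynomial-time BIC mechanisms cannot approximate welfare within $m^{o(1)}$. We are not aware of any earlier superconstant lower bound for BIC mechanisms for this problem.

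In Section~\ref{sec:learning} we turn to learning, where the equilibrium itself need not be computable. Suppose that a bidder with a fixed submodular valuation can efficiently learn to obtain $99\%$ of the utility of the best fixed bid, using value queries. We show that then \emph{every} Bayes-Nash equilibrium of the mechanism loses a factor $\Omega(n^{1/50})$, already for additive bidders with i.i.d.\ item values. The computational version assumes $\NP\not\subseteq\Ppoly$. Smoothness bounds the Bayesian price of anarchy, so smoothness with good parameters is itself a proof that no-regret learning is hard.

The main idea is as follows. A valuation is a sum of layers of increasing density and slowly decreasing weight. In each layer, a third of the items is more useful than the rest by a constant factor, but this third is hard to identify. A bidder can pretend that the useful third of layer $k+1$ is the whole of layer $k$, for all $k$ at once. This increases his value by a constant factor, except for the contribution of the densest layer, which is negligible. The pretended type has exactly the prior distribution. Hence, his expected payment does not change, whatever the payment rule is.

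In Section~\ref{sec:schemes} we construct the layers. The explicit construction is an average of terms that each depend on three item counts, and its analysis needs only the PCP theorem. Appendix~\ref{app:beyond} extends the lower bound to revenue and to equilibria of repeated auctions.

\subsection{Related Work}

Constant bounds on the Bayesian price of anarchy of simultaneous auctions are shown in~\cite{CKS16,FFGL13,ST13}. The hardness of equilibria and of learning in these auctions is studied in~\cite{CP14,DS16,DFK15}. Daskalakis and Syrgkanis~\cite{DS16} also raise the question of which formats and valuations combine efficient no-regret learning with near-optimal outcomes. Devanur et al.~\cite{DMSW15} design an auction with a small strategy space and a logarithmic price of anarchy, in which bidders answer demand queries. Braverman, Mao, and Weinberg~\cite{BMW16} prove lower bounds for a broad class of such auctions. Roughgarden~\cite{Rou14} derives lower bounds on the price of anarchy from the hardness of approximating welfare. This cannot give more than a constant for submodular valuations.

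Reductions from BIC mechanism design to algorithm design begin with Hartline and Lucier~\cite{HL10}. For general valuations, their running time depends polynomially on the size of the type space~\cite{BH11,DHKN17,HKM11}. Gergatsouli, Lucier, and Tzamos~\cite{GLT19} show that exponentially many queries are necessary for black-box reductions that do not know the feasibility constraint. Our lower bound concerns a standard problem that is fully known to the designer.

The closest earlier results are lower bounds for truthful mechanisms without a prior. Dobzinski~\cite{Dob11} treats universally truthful mechanisms with value queries. Dughmi and Vondr\'ak~\cite{DuV11} treat mechanisms that are (approximately) truthful in expectation. Dobzinski and Vondr\'ak~\cite{DoV12} transfer the latter result to succinct valuations, using list-decodable codes and assuming $\NP\not\subseteq\Ppoly$. These theorems assume incentive constraints for every valuation profile, whereas we assume a single constraint in expectation over a product prior.

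We borrow several ideas from this literature. Hiding a subset of items in a submodular function is the symmetry technique of~\cite{MSV08}. Amplifying the resulting constant gap over logarithmically many densities is due to~\cite{DuV11}, and Section~\ref{sec:learning} follows that outline. Random additive valuations with two values are used in~\cite{Dob11}. The observation that payments cannot deter a misreport that preserves the prior is a form of cyclic monotonicity~\cite{Roc87}, which also underlies~\cite{GLT19,HKM11}. The new ingredients are a gap that is the same at all scales, the layered prior on which one misreport performs the whole amplification, and the direct reduction from the PCP theorem.

Several positive results delimit our theorems. For coverage valuations there is an efficient mechanism that is truthful in expectation and has ratio $e/(e-1)$~\cite{DRY11}. If submodular bidders can answer demand queries, posted prices obtain half of the optimum for a known prior~\cite{FGL15}, and Rubinstein and Singla~\cite{RS26} obtain ratio $O(\log\log m)$ without a prior. Demand queries are NP-hard, however. Cai, Thomas, and Weinberg~\cite{CTW20} address this with a solution concept in which bidders need not respond optimally. Our results show that for general submodular valuations, a stronger oracle or a weaker solution concept is necessary.

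\section{Model and Preliminaries}
\label{sec:model}

There are $n$ bidders and a set $[m]$ of items. A valuation is a monotone function $v\colon 2^{[m]}\to\RR_{\ge0}$ with $v(\emptyset)=0$. It is \emph{submodular} if $v(S\cup\{j\})-v(S)\ge v(T\cup\{j\})-v(T)$ for all $S\subseteq T$ and $j\notin T$. A \emph{mechanism} specifies a set of bids for each bidder. It maps each bid vector to random disjoint bundles $S_1,\dots,S_n$ and random payments $p_1,\dots,p_n$. Bidder $i$ has utility $v_i(S_i)-p_i$. The mechanism may be interactive, in which case a bid is a complete plan of action. All expected payments are assumed to be finite.

Throughout the paper, $n=3^L$ is a sufficiently large power of three, and
\[
m=n^3,\qquad a=m/n=n^2,\qquad \xi=n^{-1/2}\enspace.
\]
The constants hidden in $O(\cdot)$ never depend on the mechanism or the strategies.

\paragraph{Equilibria}
Each bidder independently draws a type from a prior $\calD$ with finite support. The type determines his valuation $v_i$. A strategy $\sigma_i$ maps types to random bids. For a strategy profile $\sigma$, let $\SW(\sigma)=\sum_i\Ex{v_i(S_i)}$, and let $\OPT(\calD)$ be the expected optimal welfare. For an arbitrary valuation $v$, let
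\[
U_i(v)=\sup_{b_i}\ \Ex{v(S_i)-p_i}
\]
be the best utility that bidder $i$ can reach with a bid $b_i$ when the others draw their types from $\calD$ and follow $\sigma_{-i}$. The regret of bidder $i$ is $R_i=\Ex{U_i(v_i)}-\Ex{v_i(S_i)-p_i}$, where the second term refers to $\sigma$. We write $\Reg(\sigma)=\sum_i R_i$.

\begin{definition}
A strategy profile $\sigma$ is an \emph{$\varepsilon$-equilibrium} if $\Reg(\sigma)\le\varepsilon\cdot\SW(\sigma)$.
\end{definition}

The $0$-equilibria are the Bayes-Nash equilibria. A mechanism is BIC if bids are types and truthful reporting is a $0$-equilibrium. For $\varepsilon>0$ the definition is permissive, since it only restricts an average over bidders and types. If payments are non-negative, it includes all profiles in which no type can raise its utility by more than a factor $1+\varepsilon$.

\paragraph{Computation}
An \emph{allocation algorithm} for a mechanism and a profile $\sigma$ is a randomized algorithm that, for each type profile, outputs bundles with the same distribution as the mechanism under $\sigma$. If the strategies and the mechanism can be executed efficiently, their composition is an efficient allocation algorithm.

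In the \emph{value oracle model}, algorithms access the bidders' types only through queries for values $v_i(S)$. We count all queries, whether they are made by a strategy or by the mechanism. All other computation is free, and algorithms may depend arbitrarily on the prior. In the \emph{explicit model}, algorithms run in randomized polynomial time and receive complete descriptions of the prior and of the types. Our \emph{explicit valuations} are non-negative rational combinations of the functions defined in~\eqref{eq:explicit} below. They have descriptions of polynomial size and can be evaluated to polynomially many bits in polynomial time. Our explicit priors are efficiently samplable.

\paragraph{Learning}
Fix a mechanism and a bidder $i$ with valuation $v$. A learning algorithm chooses a bid $b_i^\tau$ in each round $\tau=1,\dots,T$, and then observes the outcome and the other bids $b_{-i}^\tau$. Let $u_i(b)$ denote the expected utility for bid vector $b$. We call the algorithm an \emph{$\varepsilon$-learner} if there is a horizon $T$ such that
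\begin{equation}
\label{eq:learner}
\Ex{\frac1T\sum_{\tau=1}^T u_i(b_i^\tau,b_{-i}^\tau)}\quad\ge\quad(1-\varepsilon)\cdot\sup_{b_i}\frac1T\sum_{\tau=1}^T u_i(b_i,b_{-i}^\tau)-\frac1n
\end{equation}
for every fixed sequence $b_{-i}^1,\dots,b_{-i}^T$ and every submodular $v$ with values in $[0,\sqrt n]$. In the explicit model we require this only for explicit valuations. Queries and running time are summed over all rounds. Any polynomial-time no-regret algorithm with a polynomial rate of convergence is a polynomial-time $0$-learner.

\paragraph{Label Schemes}
Our valuations are built from the following objects. Given a finite set $\Lambda$ of labels, a \emph{labeling} is a map $t\colon[m]\to\Lambda\cup\{\bot\}$. We write $A(t)=\{j: t(j)\ne\bot\}$ for the set of labeled items.

\begin{definition}
A \emph{label scheme} consists of a finite set $\Lambda$, a distribution $\mu$ on $\Lambda$, and a submodular valuation $g_t$ for each labeling $t$. The value $g_t(S)$ depends only on the number of items in $S$ with each label, and
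\begin{equation}
\label{eq:upper}
g_t(S)\le\sqrt{|S\cap A(t)|/a}\enspace.
\end{equation}
A \emph{key} is a set $\Lambda^*\subseteq\Lambda$ with $\mu(\Lambda^*)=1/3$ and the following property. If the items of any set $T\subseteq[m]$ receive independent labels from $\mu$ conditioned on $\Lambda^*$, then
\begin{equation}
\label{eq:key}
\Ex{g_t(T)}\ge\sqrt{|T|/a}-\xi\enspace.
\end{equation}
For $\kappa\in(0,1)$, a set $S$ is \emph{$\kappa$-revealing} for $t$ if $g_t(S)>\kappa\sqrt{|S\cap A(t)|/a}$.
\end{definition}

Thus, items with labels in a key nearly attain the bound~\eqref{eq:upper}. The next two lemmas provide schemes in which efficient algorithms miss this bound by a constant factor. They are proved in Section~\ref{sec:schemes}.

\begin{lemma}
\label{lem:oracle}
Let $\kappa=2\sqrt2/3$. There is a label scheme with a key such that the following holds. Fix $A\subseteq[m]$, and let $t$ label exactly the items of $A$, independently according to $\mu$. An algorithm that knows $A$ and makes at most $2^{n/2}$ value queries to $g_t$ outputs a $\kappa$-revealing set with probability at most $1/n$.
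\end{lemma}

\begin{lemma}
\label{lem:explicit}
There are a constant $\kappa\in(0,1)$ and a polynomial $q$ such that the following holds. Given a 3-CNF formula $\varphi$ and $n\ge q(|\varphi|)$, one can construct in time polynomial in $n$ a label scheme with explicit valuations, in which all probabilities are multiples of $1/(3n)$, and which has two properties.
\begin{enumerate}
\item[(i)] If $\varphi$ is satisfiable, the scheme has a key.
\item[(ii)] A polynomial-time test accepts every pair $(t,S)$ in which $S$ is $\kappa$-revealing for $t$, and it accepts no pair if $\varphi$ is unsatisfiable.
\end{enumerate}
\end{lemma}

For each of the two values of $\kappa$, we fix constants $\gamma\in(0,1/2]$, $\varepsilon>0$ and $\beta$ with
\begin{equation}
\label{eq:constants}
\theta:=3^{-\gamma}>\kappa,\qquad \varepsilon<1-\kappa/\theta,\qquad\beta=\gamma/4\enspace.
\end{equation}
Note that $\theta^L=n^{-\gamma}$ and $\varepsilon<\theta/\kappa-1$. In the explicit model we choose $\theta$ rational. In the value oracle model we take $\gamma=1/25$ and $\varepsilon=1/100$. Then $\theta=0.95700\ldots$ and $\kappa=0.94280\ldots$, so~\eqref{eq:constants} holds and $\theta/\kappa-1>1/67$. From now on we say \emph{revealing} for $\kappa$-revealing.

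\section{Bayes-Nash Equilibria of Arbitrary Mechanisms}
\label{sec:bne}

Fix a label scheme. For $k=0,\dots,L$, a \emph{level-$k$ labeling} is a random labeling that treats all items independently. An item receives a label drawn from $\mu$ with probability $3^k/n$, and it receives $\bot$ otherwise.

\begin{definition}
In the \emph{layered prior} $\calD$ of the scheme, a type is a tuple $t=(t^0,\dots,t^L)$ of independent labelings, where $t^k$ has level $k$. Its valuation is
\[
v_t(S)=\sum_{k=0}^L\theta^k g_{t^k}(S)\enspace.
\]
\end{definition}

These valuations are submodular. The attributes $(t^0(j),\dots,t^L(j))$ of the items $j$ are i.i.d., and $v_t(S)$ depends only on the attributes of the items in $S$. Hence, $\calD$ has independent items in the sense of~\cite{RW15}.

\begin{theorem}
\label{thm:bne}
\begin{enumerate}
\item[(a)] Let $\calD$ be the layered prior of the scheme in Lemma~\ref{lem:oracle}. For every mechanism and every strategy profile $\sigma$ that has an allocation algorithm with at most $2^{n/2}$ value queries,
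\[
\SW(\sigma)\le 67\cdot\Reg(\sigma)+O(n^{-1/25})\cdot\OPT(\calD)\enspace.
\]
\item[(b)] There are constants $\varepsilon,\beta>0$ with the following property. Suppose that a polynomial-time algorithm, given any layered prior $\calD$ of a scheme in Lemma~\ref{lem:explicit}, is an allocation algorithm for some mechanism and some $\varepsilon$-equilibrium $\sigma$ with $\SW(\sigma)\ge n^{-\beta}\cdot\OPT(\calD)$. Then $\NP=\RP$.
\end{enumerate}
\end{theorem}

Taking $\sigma$ to be truthful reporting gives the following separation from the constant-factor algorithm of~\cite{Von08}.

\begin{corollary}
\label{cor:bic}
Consider submodular bidders with a known prior that is i.i.d.\ across bidders and items. Every BIC mechanism with at most $2^{n/2}$ value queries has approximation ratio $\Omega(m^{1/75})$ for welfare. Unless $\NP=\RP$, no polynomial-time BIC mechanism for explicit valuations has approximation ratio $m^{\beta/3}$. Both statements remain true if truthful reporting is only an $\varepsilon$-equilibrium.
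\end{corollary}

We prepare the proof with three lemmas. The first one shows that the optimum is large. Its proof is in Appendix~\ref{app:opt}.

\begin{lemma}
\label{lem:opt}
If the scheme has a key, then some individually rational dominant-strategy mechanism has expected revenue at least $n/7$ under $\calD$. In particular, $\OPT(\calD)\ge n/7$.
\end{lemma}

Now suppose the scheme has a key $\Lambda^*$. The \emph{shift} $t\dn$ of a labeling $t$ is the following random labeling. Each item with $t(j)\in\Lambda^*$ receives a fresh independent label from $\mu$, and all other items receive $\bot$.

\begin{lemma}
\label{lem:shift}
Let $t$ be a level-$(k+1)$ labeling, where $0\le k<L$. Then $t\dn$ is a level-$k$ labeling. If a random set $S$ is conditionally independent of $t$ given $t\dn$, then
\begin{equation}
\label{eq:shift1}
\Ex{g_t(S)}\ge\Ex{\sqrt{|S\cap A(t\dn)|/a}}-\xi\enspace.
\end{equation}
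If, in addition, $S$ is revealing for $t\dn$ with probability at most $1/n$, then
\begin{equation}
\label{eq:shift2}
\Ex{g_t(S)}\ge\frac1\kappa\left(\Ex{g_{t\dn}(S)}-2\xi\right)\enspace.
\end{equation}
\end{lemma}

\begin{proof}
Each item lies in $A(t\dn)$ independently with probability $\mu(\Lambda^*)\cdot 3^{k+1}/n=3^k/n$. This proves the first claim.

Condition on $t\dn$ and $S$. The labels that $t$ assigns to the items of $A(t\dn)$ are then independent and distributed according to $\mu$ conditioned on $\Lambda^*$. Hence, \eqref{eq:key} applies to $T=S\cap A(t\dn)$. Since $g_t(S)\ge g_t(T)$, we obtain~\eqref{eq:shift1}.

By~\eqref{eq:upper}, all values of $g_{t\dn}$ are at most $\sqrt{m/a}=\sqrt n$. Distinguishing whether $S$ is revealing or not gives
\[
\Ex{g_{t\dn}(S)}\le\kappa\cdot\Ex{\sqrt{|S\cap A(t\dn)|/a}}+\sqrt n\cdot\frac1n\enspace.
\]
The last term equals $\xi$. Together with~\eqref{eq:shift1} and $\kappa<1$, this yields~\eqref{eq:shift2}.\qed
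\end{proof}

We shift all layers of a type at once. For $t_i=(t_i^0,\dots,t_i^L)$, define
\[
t_i'=\left((t_i^1)\dn,\dots,(t_i^L)\dn,\ \tilde t\,\right)\enspace,
\]
where $\tilde t$ is a fresh level-$L$ labeling and all shifts use independent randomness. The components of $t_i'$ are independent, and by Lemma~\ref{lem:shift} they have levels $0,\dots,L$. So if $t_i$ is drawn from $\calD$, then $t_i'$ has distribution $\calD$ as well.

\begin{lemma}
\label{lem:gain}
Suppose the scheme has a key. Let $X=(X_1,\dots,X_n)$ be a randomized map from type profiles to disjoint bundles, and let $t_1,\dots,t_n$ be drawn independently from $\calD$. Suppose that for all $i$ and $k$, the bundle $X_i(t_i,t_{-i})$ is revealing for $t_i^k$ with probability at most $1/n$. Then
\[
\sum_i\Ex{v_{t_i}(X_i(t_i',t_{-i}))}\quad\ge\quad\frac\theta\kappa\sum_i\Ex{v_{t_i}(X_i(t_i,t_{-i}))}-O(n^{1-\gamma})\enspace.
\]
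\end{lemma}

\begin{proof}
Write $S_i=X_i(t_i,t_{-i})$, $S_i'=X_i(t_i',t_{-i})$, and $W_{i,k}=\mathbf{E}[g_{t_i^k}(S_i)]$. The pair $(t_i',S_i')$ has the same distribution as $(t_i,S_i)$. Fix $k<L$. It follows that $((t_i^{k+1})\dn,S_i')$ has the same distribution as $(t_i^k,S_i)$.

The set $S_i'$ is determined by $(t_i^{k+1})\dn$ together with the other components of $t_i'$, the types $t_{-i}$, and the randomness of $X$. The latter three are jointly independent of the pair $(t_i^{k+1},(t_i^{k+1})\dn)$. Thus, \eqref{eq:shift2} applies and shows
\[
\Ex{g_{t_i^{k+1}}(S_i')}\ge\frac1\kappa\left(W_{i,k}-2\xi\right)\enspace.
\]
We multiply by $\theta^{k+1}$, sum over $k$, and discard the non-negative value of layer $0$:
\[
\Ex{v_{t_i}(S_i')}\ \ge\ \frac\theta\kappa\sum_{k=0}^{L-1}\theta^k\left(W_{i,k}-2\xi\right)\ =\ \frac\theta\kappa\left(\Ex{v_{t_i}(S_i)}-n^{-\gamma}W_{i,L}\right)-O(\xi)\enspace.
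\]
The bundles $S_i$ are disjoint, so~\eqref{eq:upper} and the Cauchy-Schwarz inequality give
\[
\sum_iW_{i,L}\ \le\ \Ex{\sum_i\sqrt{|S_i|/a}}\ \le\ \sqrt{nm/a}\ =\ n\enspace.
\]
The lemma follows by summing over $i$, because $n\xi\le n^{1-\gamma}$.\qed
\end{proof}

\paragraph{Proof of Theorem~\ref{thm:bne}.}
Let $X$ be an allocation algorithm for a mechanism and a profile $\sigma$. Suppose first that the hypotheses of Lemma~\ref{lem:gain} hold. Consider the deviation in which bidder $i$ with type $t_i$ draws $t_i'$ and bids according to $\sigma_i(t_i')$. The type $t_i'$ has distribution $\calD$ and is independent of $t_{-i}$. Therefore the bid vector has the same distribution as under $\sigma$, and the expected payment of bidder $i$ is unchanged. His regret is thus at least his gain in expected value. By Lemma~\ref{lem:gain},
\begin{equation}
\label{eq:main}
\Reg(\sigma)\ge\left(\frac\theta\kappa-1\right)\SW(\sigma)-O(n^{1-\gamma})\enspace.
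\end{equation}

For part (a), we verify the hypotheses. Fix $i$ and $k$. Condition on $A(t_i^k)$, on all other layers of bidder $i$, and on $t_{-i}$. Each query to $v_{t_i}$ can now be answered with one query to $g_{t_i^k}$. By Lemma~\ref{lem:oracle}, the bundle of bidder $i$ is revealing for $t_i^k$ with probability at most $1/n$. So~\eqref{eq:main} holds. Part (a) follows from $\theta/\kappa-1>1/67$ and Lemma~\ref{lem:opt}.

For part (b), we decide satisfiability of a formula $\varphi$ with one-sided error. Let $n$ be the smallest power of three that is at least $q(|\varphi|)$ and at least a sufficiently large constant. Build the scheme of Lemma~\ref{lem:explicit} and its layered prior $\calD$. Repeat the following $n$ times: draw a type profile, run the supposed algorithm, and apply the test of Lemma~\ref{lem:explicit} to all pairs $(t_i^k,S_i)$. Accept if some test accepts. Drawing the types requires uniform ternary digits, which can be produced from random bits with exponentially small failure probability.

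An unsatisfiable formula is never accepted. Let $\varphi$ be satisfiable, so that the scheme has a key. If $S_i$ were revealing for $t_i^k$ with probability at most $1/n$ for all $i$ and $k$, then~\eqref{eq:main} and $\Reg(\sigma)\le\varepsilon\,\SW(\sigma)$ would give
\[
\left(\frac\theta\kappa-1-\varepsilon\right)\SW(\sigma)=O(n^{1-\gamma})\enspace.
\]
The factor on the left is a positive constant. By Lemma~\ref{lem:opt} we have $\SW(\sigma)\ge n^{1-\beta}/7$, which is a contradiction because $\beta<\gamma$. Hence, each repetition accepts with probability more than $1/n$, and $\varphi$ is accepted with probability at least $1/2$.\qed

\medskip
The misreport in this proof is very simple. It relabels each item independently, and it needs only the key, which is the same for all bidders and types. Hence, part (b) remains true if regret is measured only against misreports that polynomial-size circuits can sample.

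\section{No-Regret Learning in Arbitrary Mechanisms}
\label{sec:learning}

In this section the strategy profile may have any complexity. We only assume that a single bidder can learn against it. As is usual for smooth mechanisms, we assume that payments are non-negative and that each bidder has a bid for which he pays nothing. In particular, $U_i(v)\ge0$ for every valuation $v$.

For $\eta>0$, let $\calD_\eta$ be the following prior on additive valuations. The type is a set $B\subseteq[m]$ that contains each item independently with probability $1/n$, and
\[
v_B(S)=\frac{|S\cap B|+\eta|S|}{2a}\enspace.
\]
One can think of $B$ as a set of independently available items as in~\cite{HKK16}, with a small residual value for the other items. Giving each item to a bidder whose set contains it, whenever there is one, shows $\OPT(\calD_\eta)\ge(1-1/e)n/2$.

\begin{theorem}
\label{thm:learning}
\begin{enumerate}
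\item[(a)] Consider a mechanism in which every bidder has a $\frac1{100}$-learner with at most $2^{n/2}$ value queries. For $\eta=n^{-1/50}$, every strategy profile $\sigma$ for $\calD_\eta$ satisfies
\[
\SW(\sigma)\le2\cdot\Reg(\sigma)+O(n^{-1/50})\cdot\OPT(\calD_\eta)\enspace.
\]
\item[(b)] There are constants $\varepsilon,\beta>0$ with the following property. Consider a polynomial-time mechanism with bids of polynomial length in which every bidder has a polynomial-time $\varepsilon$-learner. Let $\eta=n^{-2\beta}$. Unless $\NP\subseteq\Ppoly$, for infinitely many $n$ every strategy profile $\sigma$ for $\calD_\eta$ satisfies
\[
\SW(\sigma)\le2\cdot\Reg(\sigma)+n^{-\beta}\cdot\OPT(\calD_\eta)\enspace.
\]
\end{enumerate}
\end{theorem}

\begin{proof}
In both parts we have $\eta=n^{-\gamma/2}$. Fix a profile $\sigma$ for $\calD_\eta$.

We first turn a learner into an approximate best response, as in~\cite{DS16}. The \emph{response} of bidder $i$ for a valuation $v$ is the following experiment. Draw $\tau\in[T]$ uniformly, run the learner for $\tau$ rounds against independent samples of the other bidders' bids under $\sigma_{-i}$, and let $S$ and $p$ be his bundle and payment in round $\tau$. The bid $b_i^\tau$ is independent of $b_{-i}^\tau$, so it is a valid randomized bid against $\sigma_{-i}$. The expectation of a supremum is at least the supremum of the expectations, so~\eqref{eq:learner} gives
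\begin{equation}
\label{eq:response}
\Ex{v(S)-p}\ge(1-\varepsilon)U_i(v)-1/n\enspace.
\end{equation}

Fix a label scheme with a key. For the moment, assume the following.
\begin{quote}
$(\ast)$\quad For all $i$ and all $1\le k<L$, if $t$ is a level-$k$ labeling, then the bundle in the response of bidder $i$ for $g_t$ is revealing for $t$ with probability at most $1/n$.
\end{quote}
We claim that $(\ast)$ implies
\begin{equation}
\label{eq:learnbound}
\SW(\sigma)\le2\cdot\Reg(\sigma)+O(\eta n)\enspace.
\end{equation}
Fix a bidder $i$. Under $\sigma$, let $W_i$ be his expected value, $P_i$ his expected payment, and $x_i=\Ex{|S_i|}/a$. By the definition of regret,
\begin{equation}
\label{eq:ir}
0\le\Ex{U_i(v_B)}=W_i-P_i+R_i\le W_i+R_i\enspace.
\end{equation}
Let $\Phi_k=\Ex{U_i(g_t)}\ge0$, where $t$ is a level-$k$ labeling. We bound $\Phi_1$ from below, show that $\Phi_k$ grows geometrically, and bound $\Phi_L$ from above.

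\emph{Level $1$.} Let $t$ have level $1$. The set $B=A(t\dn)$ is distributed as in $\calD_\eta$. A bidder with valuation $g_t$ can bid according to $\sigma_i(B)$, so~\eqref{eq:shift1} gives
\[
\Phi_1\ge\Ex{\sqrt{|S_i\cap B|/a}}-\xi-P_i\enspace.
\]
For $z\ge0$ we have $\sqrt z\ge z-\max(z-1,0)$. The size of $B$ has mean $a$ and variance at most $a$, so $\Ex{\max(|B|/a-1,0)}\le a^{-1/2}\le\xi$. Moreover, $\Ex{|S_i\cap B|}/a=2W_i-\eta x_i$, and $P_i\le W_i+R_i$ by~\eqref{eq:ir}. Therefore,
\begin{equation}
\label{eq:bottom}
\Phi_1\ge W_i-R_i-\eta x_i-2\xi\enspace.
\end{equation}

\emph{From level $k$ to level $k+1$.} Let $t$ have level $k+1$, where $1\le k<L$. A bidder with valuation $g_t$ can use the response for $g_{t\dn}$. We apply~\eqref{eq:shift2}, then $p\ge0$, and then~\eqref{eq:response}:
\[
\Phi_{k+1}\ \ge\ \Ex{g_t(S)-p}\ \ge\ \frac1\kappa\left(\Ex{g_{t\dn}(S)-p}-2\xi\right)\ \ge\ \frac1\kappa\left((1-\varepsilon)\Phi_k-3\xi\right)\enspace.
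\]
By~\eqref{eq:constants}, $(1-\varepsilon)/\kappa\ge1/\theta$. Hence $\Phi_k\le\theta\,\Phi_{k+1}+3\xi/\kappa$, and by induction
\begin{equation}
\label{eq:chain}
\Phi_1\le\theta^{L-1}\Phi_L+O(\xi)\enspace.
\end{equation}

\emph{Level $L$.} For all $t$, $B$, and $S$,
\[
g_t(S)\ \le\ \sqrt{|S|/a}\ \le\ \frac{\eta|S|}{2a}+\frac1{2\eta}\ \le\ v_B(S)+\frac1{2\eta}\enspace.
\]
So $U_i(g_t)\le U_i(v_B)+1/(2\eta)$, and~\eqref{eq:ir} yields
\begin{equation}
\label{eq:top}
\Phi_L\le W_i+R_i+\frac1{2\eta}\enspace.
\end{equation}

We have $\theta^{L-1}=\eta^2/\theta\le1/3$ for large $n$, and $\xi\le\eta$. Thus, \eqref{eq:bottom}, \eqref{eq:chain}, and~\eqref{eq:top} combine to
\[
W_i-R_i-\eta x_i\le\tfrac13(W_i+R_i)+O(\eta)\enspace,
\]
that is, $W_i\le2R_i+\frac32\eta x_i+O(\eta)$. Since $\sum_ix_i\le m/a=n$, summing over $i$ proves~\eqref{eq:learnbound}.

For part (a), use the scheme of Lemma~\ref{lem:oracle}. A response makes at most $2^{n/2}$ queries to $g_t$, because the other bidders' bids are sampled without access to $g_t$. So $(\ast)$ holds, and~\eqref{eq:learnbound} gives the claim.

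For part (b), suppose that for every large $n$ some profile $\sigma^{(n)}$ violates the claimed inequality. Since $\eta=o(n^{-\beta})$, it also violates~\eqref{eq:learnbound}. Consider formulas $\varphi$ of bit length $\ell$, and let $n$ be the smallest power of three with $n\ge\max(q(\ell),\ell)$. Build the scheme of Lemma~\ref{lem:explicit}. For each $i$ and $k$, repeat the following $n\ell$ times: draw a level-$k$ labeling $t$, simulate the response of bidder $i$ for $g_t$ against $\sigma^{(n)}_{-i}$, and apply the test to $(t,S)$. Accept if some test accepts.

An unsatisfiable formula is never accepted. For a satisfiable formula the scheme has a key, so $(\ast)$ must fail, and the formula is rejected with probability at most $(1-1/n)^{n\ell}<2^{-\ell}$. The procedure runs in polynomial time once it is given its random digits and polynomially many samples of bids under $\sigma^{(n)}$. The distribution of these inputs does not depend on $\varphi$. By a union bound over the at most $2^\ell$ formulas, as in~\cite{Adl78}, one fixed choice of them is correct for all formulas of length $\ell$. With this choice as advice, we obtain $\NP\subseteq\Ppoly$.\qed
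\end{proof}

If the bid sets are finite, a Bayes-Nash equilibrium for $\calD_\eta$ exists by Nash's theorem. Syrgkanis and Tardos~\cite{ST13} show that if a mechanism is $(\lambda,\mu_1)$-smooth and bidders can withdraw, then every Bayes-Nash equilibrium with independent types obtains a $\lambda/\max(1,\mu_1)$ fraction of the optimal welfare. This gives the following consequence.

\begin{corollary}
Consider a mechanism with finite bid sets that satisfies the assumptions of Theorem~\ref{thm:learning}(a). Then even its best Bayes-Nash equilibrium for $\calD_\eta$ loses a factor $\Omega(n^{1/50})$. If it is $(\lambda,\mu_1)$-smooth for the valuations in the support of $\calD_\eta$, then $\max(1,\mu_1)/\lambda=\Omega(n^{1/50})$. Under the assumptions of Theorem~\ref{thm:learning}(b), both statements hold with the factor $n^\beta$ for infinitely many $n$, unless $\NP\subseteq\Ppoly$.
\end{corollary}

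\section{Construction of the Label Schemes}
\label{sec:schemes}

Both schemes are based on one function of two non-negative variables. Let $F(0,0)=0$, and otherwise
\[
F(x,y)=\sqrt{\max(x,y)}+\frac{\min(x,y)}{3\sqrt{\max(x,y)}}\enspace.
\]
It satisfies $F(cx,cy)=\sqrt c\,F(x,y)$ for $c\ge0$. A total amount $z$ is worth $\sqrt z$ if it is placed in one coordinate, but only $\frac{2\sqrt2}3\sqrt z$ if it is split evenly. We also use the one-sided variant
\[
H(x,y)=\begin{cases}F(x,y)&\text{if }x\ge y,\\[2pt] \frac{2\sqrt2}{3}\sqrt{x+y}&\text{if }x\le y.\end{cases}
\]
A function $f$ on $\RR^2_{\ge0}$ has \emph{diminishing increments} if, for each $d\in\RR^2_{\ge0}$, the difference $f(z+d)-f(z)$ is non-increasing in both coordinates of $z$. If $f$ is also non-decreasing, then $S\mapsto f(z+\sum_{j\in S}d_j)$ is monotone and submodular for all $z,d_1,\dots,d_m\in\RR^2_{\ge0}$. The next lemma is verified in Appendix~\ref{app:calculus}.

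\begin{lemma}
\label{lem:calculus}
The functions $F$ and $H$ are continuous, non-decreasing, and have diminishing increments. Both are at most $\sqrt{x+y}$, and $F(x,y)<\sqrt{x+y}$ if $x,y>0$.
\end{lemma}

\subsection{Value Oracles}

\paragraph{Proof of Lemma~\ref{lem:oracle}.}
Let $\Lambda=\{1,2\}$ with $\mu(1)=1/3$ and $\mu(2)=2/3$. For a set $S$, let $ax$ and $ay$ be the numbers of its items with labels $1$ and $2$. Define
\[
g_t(S)=H(x,y+1/n)-H(0,1/n)\enspace.
\]
This is a submodular valuation. By diminishing increments, $g_t(S)\le H(x,y)\le\sqrt{x+y}$, which is~\eqref{eq:upper}. By monotonicity, $g_t(S)\ge H(x,0)-H(0,1/n)\ge\sqrt x-\xi$. Hence, $\{1\}$ is a key.

Call $S$ \emph{balanced} if $x\le y+1/n$. For a balanced set,
\[
g_t(S)=g^\circ(S):=\kappa\left(\sqrt{|S\cap A|/a+1/n}-\sqrt{1/n}\right)\le\kappa\sqrt{|S\cap A|/a}\enspace.
\]
So a balanced set is not revealing, and its value depends only on $A$.

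Consider a fixed set $S$ with $s=|S\cap A|$. If $s=0$, it is balanced. Otherwise, let $Z$ be the number of its items with label $1$, which is binomial with mean $s/3$. The set is unbalanced exactly if $Z>s-Z+n$, that is, if $Z-s/3>s/6+n/2$. By Hoeffding's inequality, this has probability at most
\[
\exp\left(-\frac{2(s/6+n/2)^2}{s}\right)\le e^{-2n/3}\enspace,
\]
where we used $(s/6+n/2)^2\ge sn/3$.

Now fix the random choices of the algorithm and run it with the oracle $g^\circ$. Its queries and its output form at most $2^{n/2}+1$ sets, which do not depend on the labels. If all of them are balanced, the run with the oracle $g_t$ is identical, and the output is not revealing. This fails with probability at most $(2^{n/2}+1)e^{-2n/3}\le1/n$.\qed

\subsection{Explicit Valuations}

A \emph{triple system} is a list of triples of Boolean variables, where a variable may be repeated within a triple. An assignment satisfies a triple if exactly one of its three positions is true. We use the following standard consequence of the PCP theorem. For completeness, Appendix~\ref{app:gap} contains the reduction.

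\begin{lemma}
\label{lem:gap}
There are a rational constant $\alpha\in(0,1)$ and a polynomial $q$ such that, given a 3-CNF formula $\varphi$ and $n\ge q(|\varphi|)$, one can compute in time polynomial in $n$ a system of exactly $n$ triples with the following property. If $\varphi$ is satisfiable, some assignment satisfies all triples. Otherwise, every assignment violates at least $\alpha n$ triples.
\end{lemma}

\paragraph{Proof of Lemma~\ref{lem:explicit}.}
Take the triple system of Lemma~\ref{lem:gap}. Let $\Lambda$ be its set of variables. Let $d_u\ge1$ be the number of positions in which variable $u$ occurs, and set $\mu(u)=d_u/(3n)$. For $r\in\RR^3_{\ge0}$, write $|r|=r_1+r_2+r_3$ and
\[
G(r)=\tfrac13\big(F(r_1,r_2+r_3)+F(r_2,r_1+r_3)+F(r_3,r_1+r_2)\big)\enspace.
\]
Given a labeling $t$ and a set $S$, let $N_u$ be the number of items in $S$ with label $u$, and let $s_u=nN_u/(a\,d_u)$. For a triple $c=(u_1,u_2,u_3)$, write $s_c=(s_{u_1},s_{u_2},s_{u_3})$. We define
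\begin{equation}
\label{eq:explicit}
g_t(S)=\frac1n\sum_{c}G(s_c)\enspace,
\end{equation}
where the sum ranges over the $n$ triples. By Lemma~\ref{lem:calculus}, this is a submodular valuation, and $G(r)\le\sqrt{|r|}$. With $z=|S\cap A(t)|/a$ we have
\begin{equation}
\label{eq:average}
\frac1n\sum_c|s_c|=\frac1n\sum_ud_us_u=z\enspace.
\end{equation}
Concavity of the square root now gives $g_t(S)\le\sqrt z$, which is~\eqref{eq:upper}.

\emph{Property (i).} Let $\Lambda^*$ be the set of true variables in an assignment that satisfies all triples. Exactly $n$ positions are true, so $\mu(\Lambda^*)=1/3$. Label the items of a set $T$ independently from $\mu$ conditioned on $\Lambda^*$. Then $N_u=0$ for $u\notin\Lambda^*$. For $u\in\Lambda^*$, the count $N_u$ is binomial with mean $\nu=|T|d_u/n$ and variance at most $\nu$. We may assume $T\ne\emptyset$. From $|\sqrt{N_u}-\sqrt\nu|\le|N_u-\nu|/\sqrt\nu$ we get $\Ex{\sqrt{N_u}}\ge\sqrt\nu-1$. A triple $c$ with true variable $u$ has $G(s_c)=\sqrt{s_u}$, so
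\[
\Ex{G(s_c)}\ \ge\ \sqrt{\frac{n}{a\,d_u}}\left(\sqrt{\frac{|T|d_u}{n}}-1\right)\ \ge\ \sqrt{|T|/a}-\xi\enspace.
\]
Averaging over the triples shows that $\Lambda^*$ is a key.

\emph{Property (ii).} Consider the continuous function
\[
\Delta(r)=\frac{1+|r|}2-G(r)=\frac12\left(1-\sqrt{|r|}\right)^2+\left(\sqrt{|r|}-G(r)\right)\enspace.
\]
Both terms on the right are non-negative, and $\Delta(r)\to\infty$ as $|r|\to\infty$. By Lemma~\ref{lem:calculus}, the second term is positive if $r$ has two positive coordinates. So $\Delta$ vanishes only at the three standard unit vectors. Let $K$ be the closure of the set of all $r\in\RR_{\ge0}^3$ that do not have exactly one coordinate larger than $1/2$. It contains none of these three vectors. By compactness, $\delta=\min_{r\in K}\Delta(r)$ is a positive absolute constant, and $\delta\le\Delta(0)=1/2$. We set $\kappa=1-\alpha\delta$.

The test rejects $(t,S)$ if $z=0$. Otherwise, it sets $u$ to true exactly if $s_u>z/2$, and it accepts if this assignment violates fewer than $\alpha n$ triples. It uses only rational arithmetic, and it never accepts if $\varphi$ is unsatisfiable.

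Let $S$ be $\kappa$-revealing for $t$. Then $z>0$ by~\eqref{eq:upper}. Let $\alpha'$ be the fraction of triples that the assignment violates. Each violated triple $c$ has $s_c/z\in K$. By homogeneity and~\eqref{eq:average},
\[
1-\alpha\delta\ <\ \frac{g_t(S)}{\sqrt z}\ =\ \frac1n\sum_cG(s_c/z)\ =\ 1-\frac1n\sum_c\Delta(s_c/z)\ \le\ 1-\alpha'\delta\enspace.
\]
Hence $\alpha'<\alpha$, and the test accepts.\qed

\medskip
The valuation~\eqref{eq:explicit} has an interpretation in terms of availability. It is the expected value of a bidder who learns only after the auction which three classes of items he can use. For a known triple, a demand query could be answered by enumerating three counts. The hardness comes from having to bid before this uncertainty is resolved.

\section{Conclusion}

For submodular bidders, the hardness of Bayes-Nash equilibria and of no-regret learning is shared by all auctions with good welfare guarantees. Knowledge of the prior does not remove it, and neither does independence across items. This supports the approach of~\cite{CTW20,DS16,HKK16}, in which welfare guarantees are derived from weaker requirements on the bidders.

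We have not optimized the constants. Selling all items as one bundle in a second-price auction loses a factor of at most $n$, so the best ratio is $n^{\Theta(1)}$. It would be interesting to find the smallest $\varepsilon$ for which efficiently computable $\varepsilon$-equilibria can have a constant fraction of the optimal welfare. Furthermore, Theorem~\ref{thm:learning} concerns learners that work against any fixed distribution of competing bids. It does not exclude dynamics that reach a coarse correlated equilibrium only when all bidders follow the same protocol.

\appendix

\section{Applications to Revenue and Repeated Auctions}
\label{app:beyond}

For submodular bidders with independent items, simple mechanisms obtain a constant fraction of the optimal revenue~\cite{CZ17,RW15}. They require bidders to solve demand problems. Polynomial hardness of approximation is known for priors with correlated items~\cite{CDW13,CW20}. Our construction gives such hardness for i.i.d.\ items.

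\begin{corollary}
Restrict attention to profiles in which every bidder has non-negative expected utility. Then Theorem~\ref{thm:bne} remains true if, in its welfare guarantees, $\SW(\sigma)$ is replaced by the expected revenue and $\OPT(\calD)$ by the optimal revenue of an individually rational dominant-strategy mechanism.
\end{corollary}

\begin{proof}
The expected revenue of such a profile is at most $\SW(\sigma)$. The only property of $\OPT(\calD)$ used in the proof of Theorem~\ref{thm:bne} is that it is at least $n/7$ when the scheme has a key. By Lemma~\ref{lem:opt}, the optimal revenue has the same property.\qed
\end{proof}

Next, suppose that $m$ new items are sold in each of $T$ rounds, and that all types are redrawn independently from $\calD$ in each round. The mechanism and the bidders' algorithms may depend on the history. Let $\SW$ be the average welfare per round. Let $\Reg$ be the total amount per round that bidders can gain by unilaterally replacing their algorithms.

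\begin{corollary}
Theorem~\ref{thm:bne} holds for repeated auctions, where queries and running time are summed over all rounds.
\end{corollary}

\begin{proof}
Define an algorithm $X$ on a single type profile as follows. It picks $\tau\in[T]$ uniformly, uses its input as the types of round $\tau$, and draws the types of all other rounds itself. It then simulates the repeated auction and outputs the allocation of round $\tau$. Its expected welfare is $\SW$.

Let bidder $i$ replace his type $t_i$ by $t_i'$ independently in every round, and let him run his original algorithm exactly as if these were his true types. The distribution of the whole sequence of bids, bundles, and payments is unchanged. His average value per round becomes $\Ex{v_{t_i}(X_i(t_i',t_{-i}))}$. Hence, \eqref{eq:main} holds whenever $X$ satisfies the hypotheses of Lemma~\ref{lem:gain}. The rest of the proof of Theorem~\ref{thm:bne} applies to $X$ without change.\qed
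\end{proof}

\section{Missing Proofs}

\subsection{Proof of Lemma~\ref{lem:opt}}
\label{app:opt}

Approach the bidders in a fixed order. Offer each of them any $a/9$ of the remaining items for a total price of $1/6$. This mechanism is individually rational, and choosing optimally is a dominant strategy.

When bidder $i$ is approached, at least $8m/9$ items remain, and the set of remaining items is independent of his type. The number of remaining items whose label in $t_i^0$ belongs to the key is binomial with mean at least $(8m/9)/(3n)=8a/27$. By Chebyshev's inequality, it is at least $a/9$ with probability $1-o(1)$. Condition on the set of these items, and in this event let $T$ consist of the first $a/9$ of them. By~\eqref{eq:upper} and~\eqref{eq:key}, the random variable $1/3-g_{t_i^0}(T)$ is non-negative and has expectation at most $\xi$. By Markov's inequality, $v_{t_i}(T)\ge g_{t_i^0}(T)>1/6$ with probability at least $1-6\xi$.

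So each bidder buys with probability $1-o(1)$, and the expected revenue is at least $n/7$ for large $n$. No bidder pays more than his value, which implies $\OPT(\calD)\ge n/7$.\qed

\subsection{Proof of Lemma~\ref{lem:calculus}}
\label{app:calculus}

For $x\ge y\ge0$ and $x>0$,
\[
F(x,y)^2=x+\frac{2y}3+\frac{y^2}{9x}\le x+\frac{7y}9\enspace.
\]
By symmetry, this proves the upper bounds for $F$, and hence for $H$. It also shows continuity at the origin. Continuity elsewhere holds because the defining formulas agree on the diagonal.

For $x\ge y>0$, the first derivatives of $\sqrt x+y/(3\sqrt x)$ are
\[
F_x=\frac{3x-y}{6x^{3/2}}>0,\qquad F_y=\frac1{3\sqrt x}>0\enspace,
\]
and the second derivatives are
\[
F_{xx}=\frac{y-x}{4x^{5/2}}\le0,\qquad F_{xy}=-\frac1{6x^{3/2}}\le0,\qquad F_{yy}=0\enspace.
\]
For $y\ge x>0$ the same signs hold for $F$ by symmetry. They also hold for $\frac{2\sqrt2}3\sqrt{x+y}$. At a point $(x,x)$ with $x>0$, both partial derivatives of all three formulas equal $1/(3\sqrt x)$. Hence, $F$ and $H$ are continuously differentiable in the open quadrant.

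An axis-parallel segment meets the diagonal at most once. Therefore, the partial derivatives of $F$ and $H$ are positive and non-increasing in both coordinates throughout the open quadrant. Integrating them along the segment from $z$ to $z+d$ shows monotonicity and diminishing increments there. Both properties extend to the boundary by continuity.\qed

\subsection{Proof of Lemma~\ref{lem:gap}}
\label{app:gap}

The PCP theorem~\cite{ALMSS98,AS98} gives a rational constant $\alpha_0\in(0,1)$ and a polynomial-time map from $\varphi$ to a 3-CNF formula $\psi$ with the following property. If $\varphi$ is satisfiable, so is $\psi$. Otherwise, every assignment violates at least an $\alpha_0$ fraction of the clauses of $\psi$.

We apply a textbook version of the reduction in~\cite{Sch78}. Consider a clause $\ell_1\vee\ell_2\vee\ell_3$ of $\psi$ with variables $x_1,x_2,x_3$. Introduce new variables $f,f',\bar x_1,\bar x_2,\bar x_3,y_1,\dots,y_4$ for this clause, and the seven triples
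\begin{gather*}
(f,f,f'),\qquad(x_1,\bar x_1,f),\qquad(x_2,\bar x_2,f),\qquad(x_3,\bar x_3,f),\\
(\neg\ell_1,y_1,y_2),\qquad(y_2,\ell_2,y_3),\qquad(y_3,y_4,\neg\ell_3)\enspace,
\end{gather*}
where a negated variable $\neg x_r$ stands for $\bar x_r$. The first four triples force $f$ to be false and $\bar x_r$ to be the negation of $x_r$.

If all three literals are false, the fifth and seventh triples force $y_2$ and $y_3$ to be false, and the sixth is violated. Otherwise, we can satisfy all triples. If $\ell_2$ is true, set $y_2$ and $y_3$ to false. If $\ell_2$ is false and $\ell_1$ is true, set only $y_2$ to true. If only $\ell_3$ is true, set only $y_3$ to true. In each case $y_1$ and $y_4$ can be chosen to complete their triples.

The resulting system has some polynomial number $N$ of triples. It is satisfiable if $\varphi$ is, and otherwise every assignment violates at least $\alpha_0N/7$ triples. For $n\ge N$, repeat the list cyclically until it has length $n$. Each entry of the list then appears at least $\lfloor n/N\rfloor\ge n/(2N)$ times. The lemma follows with $\alpha=\alpha_0/14$.\qed

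\end{document}
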